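\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Ex}{\mathbf E_x}
\newcommand{\PP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}

\begin{document}
\title[Moments of the Erd\H{o}s--Hooley function]{Integral Means of the Divisor Measure and Moments of the Erd\H{o}s--Hooley Function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Erd\H{o}s--Hooley function $\Delta(n)$ is the largest number of divisors of $n$ in an interval $(e^u,e^{u+1}]$. We prove that
$\sum_{n\le x}\Delta(n)^t\sim C_t\,x(\log x)^{2^t-t-1}$ for every real $t>1$. More generally, we obtain an asymptotic formula for $\sum_{n\le x}z^{\omega(n)}\Delta(n)^t$ in the whole range $(2^t-1)z>t$. The constant is a moment of the maximal density of a random Bernoulli convolution. The Fourier transform of the distribution of divisors is a random Euler product. We treat it by a multiscale decomposition resembling the one used by Duplantier, Gayrard and Saksman for the random Riemann zeta function, and we recover the maximum from integral means with a large exponent. In the boundary case $t=z=1$ we deduce that $\sum_{n\le x}\Delta(n)\ll x(\log\log x)^{1+\log 2+\e}$. This improves the exponent $5/2$ of de la Bret\`eche and Tenenbaum.
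\end{abstract}
\maketitle

\section{Introduction}

\subsection{Concentration of divisors}
In 1979 Hooley \cite{Ho} showed that a variety of Diophantine problems, Waring's problem among them, depend on averages of the function
\[
\Delta(n):=\max_{u\in\R}\Delta(n,u),\qquad \Delta(n,u):=\#\{d\mid n:\ u<\log d\le u+1\},
\]
which Erd\H{o}s had considered a few years earlier. Let $\tau(n)$ be the number of divisors of $n$, and $\omega(n)$ the number of its distinct prime factors. The basic averages are the weighted moments
\[
S_{t,z}(x):=\sum_{n\le x}z^{\omega(n)}\Delta(n)^t,\qquad t,z>0 .
\]
The trivial bound $\Delta(n)\ge1$ and the pigeonhole bound $\Delta(n)\gg\tau(n)/\log 2n$ give
\begin{equation}\label{lower}
S_{t,z}(x)\gg x(\log x)^{z-1}+x(\log x)^{2^tz-t-1}.
\end{equation}
The second term dominates exactly when
\begin{equation}\label{super}
(2^t-1)z>t .
\end{equation}
We call this range \emph{supercritical}. It contains every unweighted moment of order $t>1$. The mean value $S_{1,1}$ lies on its boundary.

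\subsection{The moment problem}
Hall and Tenenbaum \cite[Chapters 6--7]{HT} showed that \eqref{lower} gives the correct power of $\log x$ in the supercritical range when $t\ge1$. Fourier analysis gives the exact order if $z$ is large enough in terms of $t$. For the full range, the strongest results known to us are those of de la Bret\`eche and Tenenbaum \cite{BT3}, whose upper bounds exceed \eqref{lower} by a power of $\log\log x$. This leaves open the order of magnitude of the moments, and with it the existence of an asymptotic formula.

For the mean value, Koukoulopoulos and Tao \cite{KT} proved $S_{1,1}(x)\ll x(\log\log x)^{11/4}$. The exponent was lowered to $5/2$ in \cite{BT2}, which is the best upper bound we know of. Section \ref{history} gives more background.

\subsection{Relation to the random Riemann $\zeta$-function and to freezing}
Consider the \emph{divisor measure} $\mu_n:=\tau(n)^{-1}\sum_{d\mid n}\delta_{\log d}$. For squarefree $n$, its Fourier transform is
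\begin{equation}\label{euler}
\widehat\mu_n(\xi)=\prod_{p\mid n}\frac{1+p^{-i\xi}}2 .
\end{equation}
For random $n$ this is a random Euler product. The randomness lies in the set of primes, whereas in the randomized zeta function it lies in their phases.

Duplantier, Gayrard and Saksman \cite{DGS}, building on \cite{ABH}, computed the integral means spectrum of the randomized zeta function. They group the primes into geometric ranges of $\log p$, and use the prime number theorem to determine when a range decorrelates. Their spectrum is quadratic for small exponents. For large exponents it \emph{freezes}, as in the Random Energy Model, into a linear function that records only the maximum.

Our treatment of $\mu_n$ groups the primes in a similar way, and passes from large exponents to the maximum. We cut \eqref{euler} into dyadic frequency bands, and follow the $L^R$ means of the corresponding pieces of $\mu_n$ through the ranges of primes. The recursion has two terms. One involves only the quadratic mean of \eqref{euler}. The other is the frozen contribution of individual peaks, and it contracts for all large $R$ under condition \eqref{super}. A single large but \emph{fixed} $R$ then controls the maximum, so no power of $\log\log x$ is lost.

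\subsection{Statement of main results}
Let $V_1>V_2>\dots$ have the Poisson--Dirichlet law $\mathrm{PD}(\theta)$, so that $\sum V_i=1$. Define a random probability measure on $[0,1]$ by
\[
\nu:=\mathop{\ast}_{i\ge1}\tfrac12(\delta_0+\delta_{V_i}).
\]
We shall see that for $\theta>1/\log2$ it almost surely has a continuous density $f_\theta$ on $\R$.

\begin{theorem}\label{main}
Let $t,z>0$ satisfy $(2^t-1)z>t$, and put $\theta=2^tz$. Then, as $x\to\infty$,
\[
\sum_{n\le x}z^{\omega(n)}\Delta(n)^t\sim C(t,z)\,x(\log x)^{2^tz-t-1},
\]
where
\[
C(t,z)=\frac{\E\|f_\theta\|_\infty^t}{\Gamma(\theta)}\prod_p\Big(1-\frac1p\Big)^{\theta}\Big(1+z\sum_{k\ge1}\frac{(k+1)^t}{p^k}\Big)\in(0,\infty).
\]
\end{theorem}

For instance, $\sum_{n\le x}\Delta(n)^2\sim C(2,1)\,x\log x$. By \eqref{lower}, the formula fails when $(2^t-1)z<t$. It also fails at $t=z=1$, by \cite{HT82}.

Theorem \ref{main} follows from a local limit theorem for divisors. Call a multiplicative function $g$ \emph{$\theta$-admissible} if $g(p)=\theta$ and $0\le g(p^k)\le C(k+1)^C$ for some constant $C$. Write $\Ex$ for expectation when $n\le x$ is chosen with probability proportional to $g(n)$, and set
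\[
f_{n,x}(u):=\frac{\log x}{\tau(n)}\,\Delta(n,u\log x).
\]

\begin{theorem}\label{local}
Let $\theta>1/\log2$ and let $g$ be $\theta$-admissible. Then $\nu$ almost surely has a continuous density $f_\theta$, and $f_{n,x}\to f_\theta$ in law for the uniform norm. That is, $\Ex\Psi(f_{n,x})\to\E\Psi(f_\theta)$ for every bounded functional $\Psi$ that is Lipschitz for this norm. Moreover, for every $t>0$ with $\theta(1-2^{-t})>t$,
\[
\lim_{x\to\infty}\Ex\|f_{n,x}\|_\infty^t=\E\|f_\theta\|_\infty^t<\infty .
\]
\end{theorem}

The same estimates, with $\theta=2$ and $t$ slightly less than $1$, are the main input for the boundary case.

\begin{theorem}\label{mean}
For every $\e>0$ and all $x\ge 16$,
\[
\sum_{n\le x}\Delta(n)\ll_\e x(\log\log x)^{1+\log2+\e}.
\]
\end{theorem}

Here $1+\log2=1.693\ldots$. We do not determine the true exponent for the mean value. It exceeds $1.35$, by Ford, Koukoulopoulos and Tao \cite{FKT}.

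Several ingredients come from earlier work. Estimating $\int\Delta(n,u)^q\,du$ by adding one prime at a time is the method of Maier and Tenenbaum \cite{MT84,Te85}, used also in \cite{KT,BT2}, where $q$ grows with $x$. Our change is to apply it to frequency bands, for which the linear terms cancel. Poisson models for the prime factors appear in \cite{FGK}. Continuity of densities under a similar condition is known for random self-similar measures \cite{BR}. In Theorem \ref{mean}, the restriction on the growth of the number of divisors comes from \cite{KT}, and the splitting of $n$ mirrors the construction in \cite{FKT}. The exponent $\log2$ is the one that Maier and Tenenbaum \cite{MT09} obtained for the normal order.

Section \ref{prelim} introduces the random model and proves the estimate for integral means. Theorems \ref{main} and \ref{local} are proved in Section \ref{secmain}, and Theorem \ref{mean} in Section \ref{secmean}. Section \ref{history} is a historical appendix.

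\section{Preliminaries}\label{prelim}

\subsection{Notation and first reductions}
We write $\widehat a(\xi)=\int a(u)e^{-i\xi u}du$ and call the support of $\widehat a$ the \emph{spectrum} of $a$. For a Schwartz function $\chi$ we put $\chi_h(u)=h^{-1}\chi(u/h)$. Fix a real even Schwartz function $\varphi$ with $\widehat\varphi=1$ on $[-1,1]$ and with spectrum in $[-2,2]$. For a probability measure $\mu$, let $Q(\mu)=\sup_u\mu((u,u+1])$. Thus $\Delta(n)=\tau(n)Q(\mu_n)$.

Under $\Pb_\theta$, let $\Pi$ be a random multiset of primes in which the multiplicities are independent Poisson variables of mean $\theta/p$. Let $\Pi_x$ be its part in $[2,x]$. For a finite multiset $\Sigma$ of primes, set
\[
\mu(\Sigma):=\mathop{\ast}_{p\in\Sigma}\tfrac12(\delta_0+\delta_{\log p}).
\]
The \emph{multiscale decomposition} uses the blocks
\[
\PP_k:=\{p:\ e^{k-1}<\log p\le e^k\},\qquad m_k:=\sum_{p\in\PP_k}\frac1p,\qquad k\ge0 .
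\]
The number $N_k$ of points of $\Pi$ in $\PP_k$ is Poisson with mean $\theta m_k$. Given all the $N_k$, the points are independent, and the logarithm of a point in $\PP_k$ has law
\[
\kappa_k:=m_k^{-1}\sum_{p\in\PP_k}p^{-1}\delta_{\log p}.
\]

We need two known facts about a $\theta$-admissible function $g$. First, by the Selberg--Delange method \cite[Chapter II.5]{Ten},
\begin{equation}\label{SD}
\sum_{n\le x}g(n)\sim\frac{x(\log x)^{\theta-1}}{\Gamma(\theta)}\prod_p\Big(1-\frac1p\Big)^\theta\sum_{k\ge0}\frac{g(p^k)}{p^k}.
\end{equation}
Second, let $P_1\ge P_2\ge\dots$ be the prime factors of $n$, listed with multiplicity. By a theorem of Elboim and Gorodetsky \cite{EG}, under $\Ex$ we have
\begin{equation}\label{PD}
(\log P_i/\log x)_{i\ge1}\longrightarrow \mathrm{PD}(\theta)
\end{equation}
in the sense of finite-dimensional distributions.

Call a functional $\Phi\ge0$ on probability measures \emph{monotone} if $\Phi(\mu*\mu')\le\Phi(\mu)$ for all $\mu,\mu'$. Examples are $Q$ and $\mu\mapsto\|a*\mu\|_r^t$ for $1\le r\le\infty$.

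\begin{lemma}\label{transfer}
If $g$ is $\theta$-admissible and $\Phi$ is monotone, then
$\Ex\Phi(\mu_n)\ll_g\E_\theta\Phi(\mu(\Pi_x))$.
\end{lemma}

\begin{proof}
We have $\mu_{mn}=\mu_m*\mu_n$ for coprime $m,n$. For $n\le x$, use the inequality $\log x\le x/n+\sum_{p^k\| n}\log p^k$. Since $\sum_{p^k\le y}g(p^k)\log p^k\ll y$, monotonicity gives
\[
\sum_{n\le x}g(n)\Phi(\mu_n)\ll\frac x{\log x}\sum_{m\le x}\frac{g(m)}m\Phi(\mu_m).
\]
Write $m=ab$ with $a$ squarefree, $b$ squarefull and $(a,b)=1$. Then $\Phi(\mu_m)\le\Phi(\mu_a)$, and the sum of $g(b)/b$ over squarefull $b$ converges. The probability that $\Pi_x$ consists of the prime factors of $a$, each taken once, is
\[
\frac{g(a)}{a}\exp\Big(-\theta\sum_{p\le x}\frac1p\Big)\asymp \frac{g(a)}{a(\log x)^{\theta}} .
\]
The lemma now follows from \eqref{SD}.
\end{proof}

\subsection{Key probability estimates}
We state three estimates and then prove them. The first says that the block $\PP_k$ decorrelates at frequencies much larger than $e^{-k}$.

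\begin{lemma}\label{blocks}
We have $m_k=1+O(e^{-2k})$, and the following hold.
\begin{enumerate}
\item[(i)] $\kappa_k([y,y+W])\ll We^{-k}$ for all $y\in\R$ and $W\ge1$.
\item[(ii)] If $\chi$ is a Schwartz function with $\int\chi=0$, then $\|\chi_h*\kappa_k\|_1\ll_\chi he^{-k}$ for $h\ge1$.
\end{enumerate}
\end{lemma}

The second is our estimate for integral means. Its essential feature is that $\gamma$ does not depend on $R$.

\begin{proposition}\label{means}
Suppose that $\theta,t>0$ and $\theta(1-2^{-t})>t$. There are $\gamma,R_0>0$, depending only on $\theta$ and $t$, with the following property. Let $R\ge R_0$ be an even integer, let $A\ge1$, and let $1\le h\le\log x$. Let $a\in L^1(\R)$ be real, with $\|a\|_1\le1$ and with spectrum in $\{A^{-1}\le h|\xi|\le A\}$. Then
\begin{align}
\E_\theta\|a*\mu(\Pi_x)\|_R^t&\ll_{\theta,t,A,R}(\log x)^{-t(1-1/R)}\Big(\frac h{\log x}\Big)^{\gamma},\label{LR}\\
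\E_\theta\|a*\mu(\Pi_x)\|_\infty^t&\ll_{\theta,t,A}(\log x)^{-t}\Big(\frac h{\log x}\Big)^{\gamma/2}.\label{Linf}
\end{align}
\end{proposition}

\begin{corollary}\label{high}
Let $\theta,t,\gamma$ be as above. Let $w\in L^1(\R)$ be real with compact spectrum, and let $1\le H\le\log x$. Then
\begin{equation}\label{highfreq}
\E_\theta\|(w-w*\varphi_H)*\mu(\Pi_x)\|_\infty^t\ll_{\theta,t,w}(\log x)^{-t}\Big(\frac H{\log x}\Big)^{\gamma/2}.
\end{equation}
Moreover,
\begin{equation}\label{Qbound}
\E_\theta\,Q(\mu(\Pi_x))^t\ll_{\theta,t}(\log x)^{-t}.
\end{equation}
\end{corollary}

\begin{proof}[Proof of Lemma \ref{blocks}]
The prime number theorem gives
\[
\sum_{\log p\le v}\frac1p=\log v+c+O(v^{-2}),
\]
and hence the estimate for $m_k$. It also shows that $\kappa_k=\kappa^0_k+dF$, where $\kappa_k^0$ has density $1/v$ on $(e^{k-1},e^k]$, and where $F=O(e^{-2k})$ vanishes outside this interval. This proves (i).

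For (ii), write $\chi=X'$ with $X$ a Schwartz function. The density of $\kappa_k^0$ has total variation $O(e^{-k})$, so $\|\chi_h*\kappa_k^0\|_1\ll h\|X\|_1e^{-k}$. Also $\|\chi_h*dF\|_1\le h^{-1}\|\chi'\|_1\|F\|_1\ll e^{-k}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{means}]
Put $t_0=\min(t,2)$. We have $\theta(1-2^{-t_0/2})>t/2$. For $t\le2$ this follows from $1-2^{-t}\le2(1-2^{-t/2})$, and for $t>2$ it follows from $\theta>t$. We may therefore fix $\gamma>0$ with
\begin{equation}\label{gamma}
\gamma<\theta(1-2^{-t_0/2})-t/2,\qquad 2\gamma<\theta(1-2^{-t})-t .
\end{equation}

Choose a real even Schwartz function $\chi$ with $\widehat\chi(0)=0$ and $\widehat\chi=1$ on $\{A^{-1}\le|\xi|\le A\}$. Let $b$ be any convolution of $a$ with a probability measure. Then $b=b*\chi_h$, so Young's inequality and Lemma \ref{blocks}(ii) give, for $1\le r<\infty$,
\begin{equation}\label{young}
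\|b\|_r\ll h^{-(1-1/r)},\qquad \|b\|_\infty\ll h^{-1/r}\|b\|_r,\qquad\|b*\kappa_k\|_r\ll he^{-k}\|b\|_r .
\end{equation}
The last bound also holds for the reflection of $\kappa_k$. The second bound shows that \eqref{Linf} follows from \eqref{LR} with any fixed $R\ge 2t/\gamma$.

Let $k_0=\lceil\log h\rceil+K_0$, where $K_0$ is a large integer depending on $\theta,t,A,R$. Let $b_{k_0}=a$. For $k>k_0$, let $b_k$ be the convolution of $b_{k-1}$ with $\mu(\Pi\cap\PP_k)$. Define
\[
X_r(k):=\E_\theta\big(e^{k(1-1/r)}\|b_k\|_r\big)^t .
\]
By \eqref{young}, $X_r(k_0)\ll1$. We shall prove that
\begin{equation}\label{goal}
X_R(k)\ll e^{-\gamma(k-k_0)},\qquad k\ge k_0 .
\end{equation}
Convolution with further primes does not increase norms. So \eqref{goal} with $k=\lfloor\log\log x\rfloor$ gives \eqref{LR}. If this value of $k$ is less than $k_0$, then $h\asymp\log x$, and \eqref{LR} is the first bound in \eqref{young}.

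\smallskip
\emph{Step 1: the quadratic mean of the Euler product.} By Plancherel's theorem,
\[
\|b_k\|_2^2=\frac1{2\pi}\int|\widehat a(\xi)|^2\prod_p\cos^2\Big(\frac{\xi\log p}2\Big)\,d\xi ,
\]
where $p$ runs over the points of $\Pi$ in $\PP_{k_0+1},\dots,\PP_k$. On the spectrum of $a$, for $i>k_0$,
\[
|\widehat\kappa_i(\xi)|\le\|\chi_h*\kappa_i\|_1\ll e^{-K_0}.
\]
Given $\eta>0$, we can thus take $K_0$ so large that, conditionally on the $N_i$, each factor of the product has mean at most $(1+\eta)/2$. Hence
\[
\E_\theta\big[\|b_k\|_2^2\,\big|\,(N_i)\big]\ll h^{-1}\Big(\frac{1+\eta}2\Big)^{N_{k_0+1}+\dots+N_k}.
\]
Apply Jensen's inequality with exponent $t_0/2$, and bound the remaining factor $\|b_k\|_2^{t-t_0}$ by \eqref{young}. This gives
\[
\E_\theta\|b_k\|_2^t\ll h^{-t/2}\exp\Big(-\theta\Big(1-\Big(\frac{1+\eta}2\Big)^{t_0/2}\Big)(k-k_0)\Big).
\]
For small $\eta$, the first inequality in \eqref{gamma} yields
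\begin{equation}\label{X2}
X_2(k)\ll e^{-\gamma(k-k_0)} .
\end{equation}

\smallskip
\emph{Step 2: adding one prime.} Let $R\ge\max(6,t)$ be even and let $k>k_0$. Let $b$ be as in \eqref{young}, and let $v$ have law $\kappa_k$. Put $\tilde b=b(\cdot-v)$ and $b^+=(b+\tilde b)/2$. By the binomial theorem,
\[
(b+\tilde b)^R\le b^R+\tilde b^R+R\,(b^{R-1}\tilde b+b\,\tilde b^{R-1})+2^R(b^{R-2}\tilde b^2+b^2\tilde b^{R-2}).
\]
Integrate over $\R$ and average over $v$. The first two terms give $2\|b\|_R^R$. By H\"older's inequality and the last bound in \eqref{young}, the terms with coefficient $R$ give $O(Re^{-K_0})\|b\|_R^R$. This is at most $\|b\|_R^R$ for large $K_0$.

For the remaining terms, note that $b$ has spectrum in $[-A,A]$, so
\[
\sum_{l\in\mathbb Z}\ \sup_{[l,l+1]}b^2\le\|b\|_2^2+2\|b\|_2\|b'\|_2\le(1+2A)\|b\|_2^2 .
\]
By Lemma \ref{blocks}(i), $\E\, b(u\pm v)^2\ll e^{-k}\|b\|_2^2$ uniformly in $u$. These terms therefore contribute at most a constant times
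\[
e^{-k}\|b\|_2^2\,\|b\|_{R-2}^{R-2}\le\Big(e^{-k(R/2-1)}\|b\|_2^R\Big)^{\frac2{R-2}}\Big(\|b\|_R^R\Big)^{\frac{R-4}{R-2}},
\]
where we used H\"older's inequality. By the weighted arithmetic--geometric mean inequality, their contribution is at most $\|b\|_R^R+Ce^{-k(R/2-1)}\|b\|_2^R$. Altogether,
\begin{equation}\label{oneprime}
\E\|b^+\|_R^R\le2^{2-R}\|b\|_R^R+Ce^{-k(R/2-1)}\|b\|_2^R .
\end{equation}

\smallskip
\emph{Step 3: adding one block.} Iterate \eqref{oneprime} over the $N_k$ points in $\PP_k$. Since the $L^2$ norm never increases,
\[
\E_\theta\big[\|b_k\|_R^R\,\big|\,b_{k-1},N_k\big]\le2^{(2-R)N_k}\|b_{k-1}\|_R^R+2Ce^{-k(R/2-1)}\|b_{k-1}\|_2^R .
\]
The function $y\mapsto y^{t/R}$ is concave and subadditive. Apply it, average over $N_k$ and $b_{k-1}$, and multiply by $e^{kt(1-1/R)}$. We obtain
\[
X_R(k)\le\exp\Big(t\big(1-\tfrac1R\big)-\theta m_k\big(1-2^{-t(1-2/R)}\big)\Big)X_R(k-1)+C'X_2(k-1).
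\]
By the second inequality in \eqref{gamma}, the exponential is at most $e^{-2\gamma}$ once $R\ge R_0(\theta,t)$ and $K_0$ is large. Together with \eqref{X2}, this proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{high}]
Put $h_i=2^{-i}H$, and choose $I$ with $1\le h_I<2$. Then
\[
w-w*\varphi_H=(w-w*\varphi_{h_I})+\sum_{i=1}^Iw*(\varphi_{h_i}-\varphi_{h_{i-1}}).
\]
Each term has $L^1$ norm $O_w(1)$. The first has its spectrum in a fixed compact subset of $\{|\xi|\ge1/2\}$. The $i$th term of the sum has its spectrum in $\{1/2\le h_i|\xi|\le2\}$. Apply \eqref{Linf} to each term and sum the geometric series, using Minkowski's inequality if $t\ge1$ and subadditivity if $t<1$. This gives \eqref{highfreq}.

Next, recall the Beurling--Selberg functions \cite{Va}. For each $\eta>0$ there are real $w^\pm\in L^1(\R)$ with compact spectrum such that
\begin{equation}\label{BS}
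w^-\le\one_{[-1,0)}\le w^+,\qquad\int w^\pm=1\pm\eta .
\end{equation}
We have $Q(\mu)\le\|w^+*\mu\|_\infty$ and $\|w^+*\varphi_H\|_\infty\ll1/H$. So \eqref{Qbound} follows from \eqref{highfreq} with $H=\log x$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{local}}\label{secmain}

Fix $\theta>1/\log2$, a $\theta$-admissible function $g$, and $t>0$ with $\theta(1-2^{-t})>t$. Such a $t$ exists because $\theta\log2>1$. By Lemma \ref{transfer}, the bound \eqref{highfreq} also holds for $\mu_n$ under $\Ex$. Let $\nu_n$ be the image of $\mu_n$ under $v\mapsto v/\log x$. For $H=\delta\log x$ we have
\begin{equation}\label{scale}
(\nu_n*\varphi_\delta)(u)=\log x\cdot(\mu_n*\varphi_H)(u\log x).
\end{equation}

\subsection{Preparatory tools}

\begin{lemma}\label{weak}
For fixed $\delta>0$, the function $\nu_n*\varphi_\delta$ converges in law to $\nu*\varphi_\delta$ for the uniform norm.
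\end{lemma}

\begin{proof}
By \eqref{PD} and Skorokhod's theorem, we may assume that $\log P_i/\log x\to V_i$ almost surely for every $i$. Fix $I$. The $V_i$ are distinct, so eventually each of $P_1,\dots,P_I$ divides $n$ exactly once. Then $\nu_n$ is the convolution of the measures $\frac12(\delta_0+\delta_{\log P_i/\log x})$, $i\le I$, with a probability measure supported in $[0,1-\sum_{i\le I}\log P_i/\log x]$. Since $\sum V_i=1$, it follows that $\nu_n\to\nu$ weakly. Convolution with $\varphi_\delta$ turns weak convergence on $[0,1]$ into uniform convergence.
\end{proof}

\begin{lemma}\label{density}
Almost surely $\nu$ has a continuous density $f_\theta$. We have $\E\|f_\theta\|_\infty^t<\infty$, and $\E\|f_\theta-\nu*\varphi_\delta\|_\infty^t\ll\delta^{\gamma/2}$ for $0<\delta\le1$.
\end{lemma}

\begin{proof}
Take $w=\varphi_{1/2}$, so that $w*\varphi_H=\varphi_H$ for $H\ge1$. Apply \eqref{highfreq} for two values of $H$ and use \eqref{scale}. This gives
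\begin{equation}\label{cauchy}
\Ex\|\nu_n*(\varphi_{\delta'}-\varphi_\delta)\|_\infty^t\ll\delta^{\gamma/2},\qquad \frac1{\log x}\le\delta'\le\delta\le1 .
\end{equation}
The norm in \eqref{cauchy} is a bounded continuous function of $\nu_n$. By the weak convergence just proved, the same bound holds for $\nu$ whenever $0<\delta'\le\delta\le1$. Hence $\nu*\varphi_{2^{-i}}$ converges uniformly, both almost surely and in $t$th mean. It also converges to $\nu$ in the sense of distributions, so its limit is a continuous density of $\nu$. The stated bounds follow, since $\|\nu*\varphi\|_\infty\le\|\varphi\|_\infty$.
\end{proof}

\begin{lemma}\label{approx}
We have $\lim_{\delta\to0}\limsup_{x\to\infty}\Ex\|f_{n,x}-\nu_n*\varphi_\delta\|_\infty^t=0$.
\end{lemma}

\begin{proof}
Fix $\eta>0$, take $w^\pm$ as in \eqref{BS}, and let $H=\delta\log x$. The value $f_{n,x}(u)$ lies between the two numbers $\log x\cdot(w^\pm*\mu_n)(u\log x)$. By \eqref{scale},
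\begin{align*}
\|f_{n,x}-\nu_n*\varphi_\delta\|_\infty\le{}&\eta\|\nu_n*\varphi_\delta\|_\infty+\log x\sum_\pm\|(w^\pm-w^\pm*\varphi_H)*\mu_n\|_\infty\\
&+\log x\sum_\pm\|w^\pm*\varphi_H-(1\pm\eta)\varphi_H\|_\infty .
\end{align*}
By \eqref{cauchy}, the first term has $t$th moment $O(\eta^t)$, uniformly in $\delta$. By \eqref{highfreq}, the second has $t$th moment $O_\eta(\delta^{\gamma/2})$. The third is at most
\[
\delta^{-1}\sum_\pm\int|w^\pm(v)|\,\|\varphi(\cdot-v/H)-\varphi\|_\infty\,dv,
\]
which tends to $0$ as $x\to\infty$ by dominated convergence. Let $x\to\infty$, then $\delta\to0$, and finally $\eta\to0$.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem \ref{local}]
By Lemmas \ref{density} and \ref{approx}, we may replace $f_\theta$ by $\nu*\varphi_\delta$ and $f_{n,x}$ by $\nu_n*\varphi_\delta$. The errors are arbitrarily small in $t$th mean when $\delta$ is small and $x$ is large. For fixed $\delta$, these two functions are bounded by $\|\varphi\|_\infty/\delta$. Lemma \ref{weak} therefore gives both convergence in law and convergence of the $t$th moment of the norm.
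\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The function $g(n)=z^{\omega(n)}\tau(n)^t$ is $\theta$-admissible with $\theta=2^tz$. Condition \eqref{super} reads $\theta(1-2^{-t})>t$, and it implies $\theta>1/\log2$. Since $\Delta(n)=\tau(n)\|f_{n,x}\|_\infty/\log x$, we have
\[
S_{t,z}(x)=(\log x)^{-t}\,\Ex\|f_{n,x}\|_\infty^t\sum_{n\le x}g(n).
\]
Now apply Theorem \ref{local} and \eqref{SD}. The constant is positive because $f_\theta$ is a probability density on $[0,1]$, so that $\|f_\theta\|_\infty\ge1$.
\end{proof}

\section{The mean value: proof of Theorem \ref{mean}}\label{secmean}

At $t=z=1$ the contraction in Step 3 degenerates. We split the primes at the scale where they are most abundant. Below that scale we use \eqref{Qbound}. Above it we use exponential means, with an inverse temperature $\lambda$ that increases with the scale.

\subsection{Exponential means}
Let $v_1,\dots,v_M$ be independent real random variables, and let $\rho_i=\sup_y\Pb(v_i\in[y,y+1])$. Define
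\[
F_0(u)=e^{-|u|},\qquad F_i(u)=F_{i-1}(u)+F_{i-1}(u-v_i),\qquad D_i=\|F_i\|_\infty .
\]
An interval of length $1$ contains at most $2D_i$ of the $2^i$ subset sums of $v_1,\dots,v_i$. For $\lambda>0$, set
\[
Z_i(\lambda):=\frac1{\lambda2^i}\int_\R\big(e^{\lambda F_i(u)}-1\big)\,du .
\]

\begin{lemma}\label{facts}
The quantity $Z_i(\lambda)$ is nondecreasing in $i$ and in $\lambda$. Moreover:
\begin{enumerate}
\item[(i)] $Z_i(\lambda)\le2e^{\lambda D_i}$, and $Z_i(\lambda')\le e^{(\lambda'-\lambda)D_i}Z_i(\lambda)$ for $\lambda'\ge\lambda$;
\item[(ii)] $Z_i(\lambda)\le Z_{i-1}(2\lambda)$;
\item[(iii)] $\lambda D_i\le(1+\e)\log\big(1+\lambda2^iZ_i(\lambda)\big)+O_\e(1)$ for every $\e>0$;
\item[(iv)] $\E\big[Z_i(\lambda)-Z_{i-1}(\lambda)\mid v_1,\dots,v_{i-1}\big]\le\lambda2^i\rho_i\,(1+\lambda D_{i-1})\,Z_{i-1}(\lambda)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Monotonicity in $\lambda$ and (i) follow from $(e^{\lambda y}-1)/\lambda=\int_0^ye^{\lambda s}ds$ and $\int F_i=2^{i+1}$. Part (ii) follows from $2e^{\lambda(y+y')}\le e^{2\lambda y}+e^{2\lambda y'}$.

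We have $|F_i'|\le F_i$ almost everywhere. If $y=\lambda D_i\ge2$, then $\lambda F_i\ge y-1$ within distance $1/y$ of a maximum point of $F_i$. Hence $\lambda2^iZ_i(\lambda)\ge2(e^{y-1}-1)/y$, which gives (iii).

Finally, let $G=e^{\lambda F_{i-1}}-1$. Then
\[
Z_i(\lambda)-Z_{i-1}(\lambda)=\frac1{\lambda2^i}\int G(u)G(u-v_i)\,du\ge0 .
\]
Since $ye^y\le(1+y)(e^y-1)$, we have $|G'|\le(1+\lambda D_{i-1})G$. Averaging over $v_i$ therefore gives
\[
\E\, G(u-v_i)\le\rho_i\sum_{l\in\mathbb Z}\sup_{[l,l+1]}G\le\rho_i(2+\lambda D_{i-1})\int G .
\]
As $\int G=\lambda2^{i-1}Z_{i-1}(\lambda)$, this proves (iv).
\end{proof}

\begin{lemma}\label{stable}
Let $\lambda,\Theta>0$ and let $T$ be a stopping time. On the event that $T\le M$ and $Z_T(\lambda)\le\Theta$,
\[
\Pb\big(Z_M(\lambda)>2\Theta\mid v_1,\dots,v_T\big)\ll\lambda\Theta\sum_{T<i\le M}2^i\rho_i\big(i+\log(1+\lambda\Theta)\big).
\]
\end{lemma}

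\begin{proof}
Stop $Z_i(\lambda)$ when it first exceeds $2\Theta$. As long as $Z_{i-1}(\lambda)\le2\Theta$, Lemma \ref{facts}(iii) gives $1+\lambda D_{i-1}\ll i+\log(1+\lambda\Theta)$. Sum Lemma \ref{facts}(iv) over $i>T$ to bound the expected increase of the stopped process. This increase is nonnegative, and it exceeds $\Theta$ on the event in question. Markov's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{poly}
Let $\mathcal A=1+\sum_{i\le M}i2^i\rho_i$. For every $r\ge1$ we have $\E D_M^r\ll_r((M+1)\mathcal A)^r$.
\end{lemma}

\begin{proof}
Fix an integer $q\ge r+1$, and let $0<\lambda\le2^{-q}$. For $0\le l\le q$, put $\lambda_l=2^{q-l}\lambda$ and $\Theta_l=6\cdot2^l$. Let $T_0=0$. Let $T_{l+1}$ be the first $i>T_l$ with $Z_i(\lambda_l)>2\Theta_l$, and $T_{l+1}=\infty$ if there is none.

We claim that $Z_{T_l}(\lambda_l)\le\Theta_l$ whenever $T_l<\infty$. For $l=0$ this is Lemma \ref{facts}(i). The induction step follows from Lemma \ref{facts}(ii), since
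\[
Z_{T_{l+1}}(\lambda_{l+1})\le Z_{T_{l+1}-1}(\lambda_l)\le2\Theta_l=\Theta_{l+1}.
\]
Applying Lemma \ref{stable} $q$ times gives $\Pb(T_q<\infty)\ll_q(\lambda\mathcal A)^q$.

If $T_q=\infty$, then $Z_M(\lambda)\le Z_M(\lambda_l)\le\Theta_q$ for some $l<q$. Lemma \ref{facts}(iii) then gives $D_M\le C_q(M+1)/\lambda$. Taking $\lambda=1/(y\mathcal A)$, we get
\[
\Pb\big(D_M>C_q\,y\,(M+1)\mathcal A\big)\ll_qy^{-q},\qquad y\ge2^q,
\]
and the lemma follows.
\end{proof}

\subsection{Splitting at the peak}
For a finite multiset $\Sigma$ of primes, let
\[
\Delta(\Sigma;W):=2^{|\Sigma|}\sup_u\mu(\Sigma)\big((u,u+W]\big).
\]
This quantity does not decrease when primes are added. Put $L=\log\log x$ and $J=\lceil L\rceil$. We may assume that $L$ is large.

For any functional $\Phi\ge0$ and any $y\ge2$, the Poisson law gives
\begin{equation}\label{tilt}
\E_1\big[2^{|\Pi_y|}\Phi(\Pi_y)\big]=\exp\Big(\sum_{p\le y}\frac1p\Big)\E_2\Phi(\Pi_y)\asymp\log y\cdot\E_2\Phi(\Pi_y).
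\end{equation}
Combining this with Lemma \ref{transfer} for $g=\tau$ and $\Phi=Q$, we obtain
\begin{equation}\label{red}
\sum_{n\le x}\Delta(n)\ll x\,\E_1\Delta(\Pi_x;1).
\end{equation}

For $0\le j\le J$, let $\Sigma_j$ be the part of $\Pi$ in $\PP_0,\dots,\PP_j$, and let $\Sigma_j'$ be the part in $\PP_{j+1},\dots,\PP_J$. Set $\Lambda_j=\sum_{p\in\Sigma_j}\log p$. All subset sums of logarithms from $\Sigma_j$ lie in $[0,\Lambda_j]$, so
\[
\Delta(\Pi_x;1)\le\Delta(\Sigma_j;1)\,\Delta(\Sigma'_j;1+\Lambda_j)\le\Delta(\Sigma_j;1)\,(2+e^{-j}\Lambda_j)\,\Delta(\Sigma_j';e^j).
\]
Consider the walk $U_k=(N_0+\dots+N_k)\log2-k$, and the events
\[
\mathcal V_j=\{U_k\le U_j\text{ for }0\le k\le j\},\qquad\mathcal W_j=\{U_k\le U_j\text{ for }j<k\le J\}.
\]
They depend only on $\Sigma_j$ and $\Sigma_j'$ respectively, and both occur when $j$ is a maximum point of the walk. By independence,
\begin{equation}\label{split}
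\E_1\Delta(\Pi_x;1)\le\sum_{j=0}^JA_jB_j,
\end{equation}
where
\[
A_j=\E_1\big[\Delta(\Sigma_j;1)(2+e^{-j}\Lambda_j)\one_{\mathcal V_j}\big],\qquad B_j=\E_1\big[\Delta(\Sigma'_j;e^j)\one_{\mathcal W_j}\big].
\]
Theorem \ref{mean} follows from \eqref{red}, \eqref{split} and the next two lemmas. In both, $\e>0$ is small and fixed, the bounds are uniform in $j$, and the constant in $O(\e)$ is absolute.

\begin{lemma}\label{Aj}
We have $A_j\ll_\e L^{O(\e)}$.
\end{lemma}

\begin{proof}
Let $Y=e^jQ(\mu(\Sigma_j))=e^{-U_j}\Delta(\Sigma_j;1)$. By \eqref{tilt},
\[
A_j\ll\E_2\big[Y(2+e^{-j}\Lambda_j)\one_{\mathcal V_j}\big].
\]
We have $2(1-2^{-t})>t$ for $0<t<1$. So \eqref{Qbound} gives $\E_2Y^{1-\e}\ll_\e1$.

Now condition on the $N_k$, and apply Lemma \ref{poly} to the logarithms of the $M=|\Sigma_j|$ points, listed block by block. If the $i$th point lies in $\PP_k$, then $2^i\rho_i\ll e^{U_k}$ by Lemma \ref{blocks}(i). On $\mathcal V_j$ we have $U_k\le U_j$ and $U_j\ge U_0\ge0$. Hence $\mathcal A\ll(M+1)^2e^{U_j}$, and
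\[
\E_2[Y^2\one_{\mathcal V_j}]\ll\E_2(M+1)^6\ll L^6 .
\]
By H\"older's inequality,
\[
\E_2[Y^{1+\e}\one_{\mathcal V_j}]\le\big(\E_2Y^{1-\e}\big)^{\frac{1-\e}{1+\e}}\big(\E_2[Y^2\one_{\mathcal V_j}]\big)^{\frac{2\e}{1+\e}}\ll_\e L^{12\e}.
\]
Finally, $e^{-j}\Lambda_j\le\sum_{k\le j}N_ke^{k-j}$ has moments of every order, bounded uniformly in $j$. One more application of H\"older's inequality completes the proof.
\end{proof}

\begin{lemma}\label{Bj}
We have $B_j\ll_\e L^{\log2+O(\e)}$.
\end{lemma}

\begin{proof}
Implied constants in $\ll$ may depend on $\e$. List the points $p_1,\dots,p_M$ of $\Sigma_j'$ block by block, and put $v_i=e^{-j}\log p_i$. Then $\Delta(\Sigma_j';e^j)\le2D_M$. For real $s\ge0$, let $M_s$ be the number of these points in blocks $\PP_k$ with $k\le j+s$.

Conditionally on the $N_k$, the $v_i$ are independent, and Lemma \ref{blocks}(i) gives $\rho_i\ll e^{-s}$ when $p_i\in\PP_{j+s}$. On $\mathcal W_j$ we have $M_s\log2\le s$ for all $s$, and so $2^i\rho_i\ll1$ for all $i$. Lemma \ref{poly} then gives
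\begin{equation}\label{crude}
\E_1\big[D_{M_s}^r\mid(N_k)\big]\ll_rs^{3r}\qquad\text{on }\mathcal W_j,\text{ for }s\ge1 .
\end{equation}
In particular $\E_1[D_M^2\one_{\mathcal W_j}]\ll L^6$. By the Cauchy--Schwarz inequality, it is enough to prove that $D_M\ll L^{\log2+O(\e)}$ on $\mathcal W_j$, outside an event of probability $O(L^{-6})$.

Let $s_0=\lceil(\log L)^2\rceil$. Each $M_s$ is a Poisson variable of mean at most $s+O(1)$. By Chernoff's bound, outside an event of probability $O(L^{-6})$,
\begin{equation}\label{typical}
M_s\le(1+\e)s\qquad\text{for all }s\ge s_0 .
\end{equation}
From now on we fix values of the $N_k$ that satisfy $\mathcal W_j$ and \eqref{typical}. Define
\[
\beta=1-\log2-2\e,\qquad \eta=\frac{\beta\e}{(1+\e)^4},\qquad s_l=(1+\e)^ls_0,\qquad\lambda_l=L^{-\e}(1+\eta)^l .
\]
Note that $\lambda_l\le s_l$. We prove by induction on $l$ that, with high probability,
\begin{equation}\label{ind}
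Z_{M_{s_l}}(\lambda_l)\le e^{\beta s_l}.
\end{equation}

By \eqref{crude} with $r$ large, $D_{M_{s_0}}\le L^\e$ outside an event of probability $O(L^{-6})$. Lemma \ref{facts}(i) then gives \eqref{ind} for $l=0$.

Suppose that \eqref{ind} holds for some $l$, and apply Lemma \ref{stable} with $T=M_{s_l}$ and $\Theta=e^{\beta s_l}$. By \eqref{typical}, the conditional probability that $Z_M(\lambda_l)>2e^{\beta s_l}$ is
\[
\ll s_le^{\beta s_l}\sum_{s>s_l}s\,e^{((1+\e)\log2-1)s}\ll s_l^2e^{-\e s_l}.
\]
Outside this event, Lemma \ref{facts}(iii) and \eqref{typical} give
\begin{equation}\label{Dl}
\lambda_lD_{M_{s_{l+1}}}\le(1+\e)^3(\log2+\beta)s_l+O(\log s_l)\le(1+\e)^3s_l ,
\end{equation}
because $\log2+\beta=1-2\e$ and $L$ is large. We now raise the inverse temperature. By Lemma \ref{facts}(i) and \eqref{Dl},
\[
Z_{M_{s_{l+1}}}(\lambda_{l+1})\le2\exp\big(\beta s_l+\eta(1+\e)^3s_l\big)=2\exp\Big(\beta s_l+\frac{\beta\e s_l}{1+\e}\Big)\le e^{\beta s_{l+1}} .
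\]
This is \eqref{ind} for $l+1$. The total probability of failure in the induction steps is
$\ll\sum_ls_l^2e^{-\e s_l}\ll L^{-6}$.

Finally, take the least $l$ with $s_{l+1}\ge J$. Then $M_{s_{l+1}}=M$ and $s_l\asymp L$. Also $\lambda_l=L^{-\e}(s_l/s_0)^\alpha$, where
\[
\alpha=\frac{\log(1+\eta)}{\log(1+\e)}=1-\log2+O(\e).
\]
So \eqref{Dl} gives $D_M\ll s_l/\lambda_l\ll L^{\log2+O(\e)}$, as required.
\end{proof}

\section{A brief history of the $\Delta$-function}\label{history}

Hooley \cite{Ho} bounded the mean value by $O(x(\log x)^{4/\pi-1})$. In our notation, his argument rests on the inequality
\[
Q(\mu_n)\ll\int_{-1}^1|\widehat\mu_n(\xi)|\,d\xi ,
\]
that is, on the first integral mean of the Euler product \eqref{euler}. This inequality discards the phase of $\widehat\mu_n$, which the means in Proposition \ref{means} retain. Hall and Tenenbaum \cite{HT82} proved the lower bound $S_{1,1}(x)\gg x\log\log x$, and Tenenbaum \cite{Te85} reduced the upper bound to $x(\log x)^{o(1)}$. An upper bound by a power of $\log\log x$ came only with \cite{KT}. It was followed by the refinements \cite{FKT,BT2} and by the moment bounds of \cite{BT3}.

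The study of the normal order has run in parallel. Maier and Tenenbaum \cite{MT84} proved Erd\H{o}s's conjecture that $\Delta(n)>1$ for almost all $n$. In \cite{MT09} they showed that $\Delta(n)\le(\log\log n)^{\log2+o(1)}$ for almost all $n$. De la Bret\`eche and Tenenbaum \cite{BT1} lowered this exponent to $0.6102\ldots$, while Ford, Green and Koukoulopoulos \cite{FGK} obtained the exponent $0.3533\ldots$ in the lower bound.

The decomposition \eqref{split} connects the two problems. Up to $L^{o(1)}$, the mean value is at most the number of possible positions of the peak, which is about $L$, multiplied by $\max_jB_j$. Each $B_j$ measures the concentration of divisors when the prime factors never become unusually abundant. Any improvement of Lemma \ref{Bj} would pass directly to Theorem \ref{mean}.

\end{document}
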